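\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\bO}{\mathcal{O}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\dif}{\mathop{}\!\mathrm{d}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}
\title[Focusing NLS equation with finite-genus backgrounds]
{The nonlinear stage of modulational instability for the focusing nonlinear Schr\"odinger equation with finite-genus backgrounds}
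\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the focusing nonlinear Schr\"odinger equation for initial data that approach, faster than exponentially, two algebro-geometric solutions of arbitrary genera as $x\to\pm\infty$. No smallness or spectral condition is imposed. We show that the long-time behavior on the ray $x=\xi t$ is governed by a hyperelliptic curve, which is obtained by minimizing a Dirichlet integral and depends only on $\xi$ and on the branch points of the backgrounds. For all backgrounds, these curves determine the limiting profile of the intensity. For almost all backgrounds and almost all rays, the solution is asymptotically an algebro-geometric solution on the curve, possibly carrying finitely many breathers. When the two backgrounds coincide and are nonzero, the curve differs from that of the background in a nonempty wedge, which is the same for every nonzero perturbation. The proof rests on a maximum principle for the fundamental solution of the Lax pair.
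\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
The focusing nonlinear Schr\"odinger (NLS) equation
\begin{equation}\label{NLS}
iq_t+q_{xx}+2|q|^2q=0,\qquad x\in\R,
\end{equation}
is the basic model of modulational instability in optics and in deep water. Zakharov and Shabat \cite{ZS} found that it is the compatibility condition of the Lax pair $\Psi_x=A\Psi$, $\Psi_t=B\Psi$, where
\begin{equation}\label{lax}
A=\begin{pmatrix}-iz&q\\-\bar q&iz\end{pmatrix},\qquad
B=\begin{pmatrix}-2iz^2+i|q|^2&2zq+iq_x\\-2z\bar q+i\bar q_x&2iz^2-i|q|^2\end{pmatrix}.
\end{equation}
Linear theory shows that perturbations of a plane wave grow exponentially. It does not say which state replaces the wave once the growth has saturated.

For a localized perturbation of a plane w, Whitham theory predicts an expanding wedge filled by a modulated elliptic wave \cite{EGKK}. Biondini and Mantzavinos \cite{BM} proved this for data without discrete spectrum, using the nonlinear steepest descent method of \cite{DZ,DVZ}. A pair of eigenvalues was added in \cite{BLM}; see also \cite{ZGW} for Painlev\'e asymptotics. The Riemann problem with two different plane waves was studied by Bikbaev \cite{Bik}, by Buckingham and Venakides \cite{BV}, and by Boutet de Monvel, Lenells and Shepelsky \cite{BLS1,BLS2,BLS3}, who found several scenarios with sectors of genus up to three. The case of one vanishing background is treated in \cite{BKS}. In these works the curve that carries the asymptotics is found case by case.

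For backgrounds of higher genus, the theory is well developed when the Lax operator is self-adjoint. We refer to \cite{KT} for the Toda lattice, to \cite{MT} for the KdV equation, and to Fan, Li, Yang and Zhang \cite{FLYZ} for the defocusing NLS equation. There the background keeps its curve and only its phases are shifted. In the focusing case, the scattering theory for elliptic backgrounds was constructed in \cite{GJZZ1,GJZZ2}, and Painlev\'e asymptotics on a finite-genus background were considered in \cite{MF}. To our knowledge, the state created by the instability has not been determined for general backgrounds of positive genus.

Here we treat the Cauchy problem for \eqref{NLS} with
\begin{equation}\label{data}
q(x,0)=q_0(x)\sim p_\pm(x,0),\qquad x\to\pm\infty,
\end{equation}
where $p_\pm$ are algebro-geometric solutions with affine spectral curves
\[
\Gamma_\pm:\quad w^2=R_\pm(z).
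\]
The polynomials $R_\pm$ are real and monic, of degree $2n_\pm+2$, with simple non-real roots. We allow $n_\pm=-1$, in which case $p_\pm=0$ and $\Gamma_\pm$ consists of two copies of $\C$. The choice $p_+=p_-$ gives the focusing counterpart of the problem in \cite{FLYZ}, and $p_+\ne p_-$ gives the general finite-genus Riemann problem. We show that a single extremal problem selects the asymptotic curve in all these cases.

\section{Statement of results}
Let $\Gamma=\Gamma_+\sqcup\Gamma_-$, regarded as a four-sheeted covering of the $z$-plane. Near infinity, the \emph{principal sheets} are $w\sim-z^{n_++1}$ on $\Gamma_+$ and $w\sim z^{n_-+1}$ on $\Gamma_-$. Let $\cB$ be the set of roots of $R_+R_-$ in the upper half-plane $\C^+$, and let $m$ be the number of its points.

\begin{definition}\label{def:S}
An S-configuration for $\xi\in\R$ consists of a continuous function $U\ge0$ on $\overline{\C^+}$ that vanishes on $\R$, and a continuous section $\kappa$ of $\Gamma$ over $D=\{U>0\}$, with the following properties.
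\begin{itemize}
\item[\rm(a)] There is a real rational function $Q(z)=(4z+\xi)^2+\bO(z^{-1})$, whose finite poles are simple and lie in $\cB\cup\overline{\cB}$, such that near each point of $\overline{\C^+}$ where $Q\neq0,\infty$ we have $U=|\Im\Theta|$ for some primitive $\Theta$ of $\sqrt Q$.
\item[\rm(b)] On the two sides of each arc of $K=\{z\in\C^+:U(z)=0\}$, the section $\kappa$ lies on different sheets.
\item[\rm(c)] For large $z$, $\kappa$ lies on the principal sheet of $\Gamma_+$ if $\arg z=\pi/4$, and on that of $\Gamma_-$ if $\arg z=3\pi/4$.
\end{itemize}
The configuration, and the ray $x=\xi t$, are called regular if every point of $\cB\cap K$ is a pole of $Q$, the zeros of $Q$ on $K$ are simple, and the real zeros of $Q$ are double.
\end{definition}

Let $R_\xi$ be the monic polynomial with simple roots at the zeros and poles of $Q$ of odd order. We define a curve $\Gamma_\xi$ and a real number $\fm(\xi)$ by
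\begin{equation}\label{def:m}
\Gamma_\xi:\ w^2=R_\xi(z),\qquad Q(z)=(4z+\xi)^2-\frac{4\fm(\xi)}{z}+\bO(z^{-2}).
\end{equation}
In the next theorem, $f_+$ and $g_+$ are the quasimomentum and the quasienergy of $\Gamma_+$; see Section \ref{sec:AG}.

\begin{theorem}\label{thm:curve}
Let $R_\pm$ be as above.
\begin{itemize}
\item[\rm(a)] For every $\xi\in\R$ there is exactly one S-configuration. Moreover $\deg R_\xi\le4m$, so the genus of $\Gamma_\xi$ is at most $2m-1$.
\item[\rm(b)] If $\pm\xi$ is large, then $R_\xi=R_\pm$. If $R_+=R_-\neq1$, then $W=\{\xi:R_\xi\ne R_+\}$ is bounded, open and nonempty. It consists of those $\xi$ for which the far ends of the rays $\arg z=\pi/4$ and $\arg z=3\pi/4$ lie in the same component of $\{z\in\C^+:\Im(\xi f_++g_+)\neq0\}$.
\item[\rm(c)] Fix $m$, and fix which points of $\cB$ are roots of $R_+$ and which are roots of $R_-$. For almost every position of these points in $(\C^+)^m$, almost every $\xi$ is regular. If $m\le1$, this holds for every position.
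\end{itemize}
\end{theorem}

\begin{assumption}\label{asum}
The function $q_0$ is smooth, and $q_0-p_\pm(\cdot,0)$ and its derivatives decay faster than every exponential as $x\to\pm\infty$. In addition, $q_0\not\equiv p_+(\cdot,0)$.
\end{assumption}

Compactly supported and Gaussian perturbations of any size are allowed. We show in Appendix \ref{app} that there is a unique global smooth solution $q$ for which $q-p_\pm$ is of Schwartz class as $x\to\pm\infty$, locally uniformly in $t$. Let $\Phi(z;x,t)$ be the matrix solution of its Lax pair with $\Phi(z;0,0)=I$.

We write $\cT(R)$ for the set of algebro-geometric solutions with the curve $w^2=R(z)$. The Jost solutions of $q_0$ attach a line $\ell(P)\subset\C^2$ to each $P\in\Gamma$; see Section \ref{sec:Jost}. A \emph{resonance} for $\xi$ is a point $c\in K\setminus\cB$ at which two different sheets used by $\kappa$ near $c$ carry the same line. Thus resonances are zeros of the continued scattering coefficients that happen to lie on $K$. They are finite in number, and they belong to a discrete set independent of $\xi$.

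\begin{theorem}\label{mainthm}
Under Assumption \ref{asum}, the following holds as $t\to+\infty$.
\begin{itemize}
\item[\rm(a)] {\rm(Arbitrary rays)} For every $\xi\in\R$, with $U$ taken from its S-configuration,
\begin{equation}\label{growth}
t^{-1}\log\|\Phi(z;\xi t,t)\|\to U(z)\qquad\text{uniformly in }\overline{\C^+}.
\end{equation}
For all $\xi_1<\xi_2$,
\begin{equation}\label{mass}
\int_{\xi_1t}^{\xi_2t}|q(x,t)|^2\dif x=\big(\fm(\xi_2)-\fm(\xi_1)\big)t+o(t).
\end{equation}
If $\xi_1$ and $\xi_2$ are regular, the error in \eqref{mass} is $\bO(1)$.
\item[\rm(b)] {\rm(Regular rays without resonances)} If $\xi$ is regular and has no resonance, then there is a solution $p_\xi\in\cT(R_\xi)$ such that
\begin{equation}\label{pointwise}
q(\xi t+x,t)=p_\xi(\xi t+x,t)+o(1),
\end{equation}
locally uniformly in $x$, together with all derivatives.
\item[\rm(c)] {\rm(Regular rays with resonances)} If $\xi$ is regular, then the translates $q(\xi t+\cdot\,,t+\cdot)$, $t\ge0$, are precompact in $C^\infty_{\rm loc}(\R^2)$. Their limit points as $t\to+\infty$ lie in $\cT(\Pi^2R_\xi)$, for a real monic polynomial $\Pi$ whose roots in $\overline{\C^+}$ are resonances.
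\end{itemize}
\end{theorem}

The curve $\Gamma_\xi$ and the profile $\fm$ do not depend on the perturbation. In this sense the nonlinear stage of modulational instability is universal on every finite-genus background. On a background of genus $n$, the genus inside the wedge $W$ is at most $2n+1$. For a plane wave this bound is the genus one of \cite{BM}. For two different plane waves, the bound $2m-1=3$ is the largest genus found in \cite{BLS1,BLS2}. For a given regular ray, resonances can be removed by an arbitrarily small change of $q_0$; see Remark \ref{rem:res}.

In the cases that they cover, the papers cited in the introduction also give explicit phases and error estimates, which we do not pursue. On irregular rays, which play the role of the transition regions of \cite{FLYZ,BLS3}, we prove only part (a). For the null set of backgrounds excluded in Theorem \ref{thm:curve}(c), we do not know whether almost every ray is regular.

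Definition \ref{def:S} is modeled on the extremal domains of Stahl \cite{St} in Pad\'e approximation; see also \cite{GR}, and \cite{Bus} for piecewise analytic functions. Related extremal problems for the semiclassical limit of \eqref{NLS} appear in \cite{KMM,KR}. Our proof of existence and uniqueness follows the theory of harmonic maps into trees \cite{GS,Wo}. The Airy model in Section \ref{sec:reg} is the standard one \cite{DKMVZ}.

\vspace{2mm}
\paragraph{\bf Outline of the paper}
Section \ref{sec:pre} contains the scattering theory that we need. Theorem \ref{thm:curve} is proved in Section \ref{sec:ext}. In Section \ref{sec:arb} we introduce a quantity $\cN$ that measures the deviation of $\Phi$ from the S-configuration, and show that $\log\cN=o(t)$. In Section \ref{sec:reg} we show that $\cN$ is bounded on regular rays and identify the limits. Section \ref{sec:proof} completes the proof of Theorem \ref{mainthm}.

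\vspace{2mm}
\paragraph{\bf Notation}
\begin{itemize}
\item We write $z=\lambda+iy$, $\partial=\partial/\partial z$ and $\sigma_3=\operatorname{diag}(1,-1)$. Vectors carry the Euclidean norm $|\cdot|$ and matrices the operator norm $\|\cdot\|$.
\item For a vector function $v$ we set $v^\sharp(z)=\big(\overline{v_2(\bar z)},-\overline{v_1(\bar z)}\big)^T$.
\item $\Omega=\{|z|\ge\varrho,\ y\ge0\}$, where $\varrho$ is large and may be increased finitely many times. The harmonic measure of the semicircle $|z|=\varrho$ in $\Omega$ is $\varpi(z)$. Note that $\varpi(iy)\le C/y$.
\item $a\asymp b$ means $C^{-1}b\le a\le Cb$.
\end{itemize}

\section{Preliminaries}\label{sec:pre}
The matrix $\Phi$ is entire in $z$, has determinant one, and is unitary for real $z$. Moreover $(\Phi v)^\sharp=\Phi v^\sharp$, so $\|\Phi(\bar z)\|=\|\Phi(z)\|$. We write $\Phi_p$ for the corresponding matrix of another solution $p$.

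\subsection{The algebro-geometric solutions}\label{sec:AG}
Let $R$ be a real monic polynomial of degree $2n+2$ without real roots. By definition, a solution $p$ of \eqref{NLS} belongs to $\cT(R)$ if there is a trace-free matrix polynomial $M(z;x,t)=z^{n+1}\sigma_3+\cdots$, Hermitian for real $z$, such that
\begin{equation}\label{M}
M^2=R(z)I,\qquad M_x=[A,M],\qquad M_t=[B,M].
\end{equation}
If the roots of $R$ are simple, $\cT(R)$ is the torus of theta-function solutions of genus $n$ \cite{BBEIM,Pr}. Multiple roots allow solitons and breathers on such a solution.

Only \eqref{M} will be used. Its second equation expresses $p$ linearly through the coefficient of $z^n$ in $M$. Hence the coefficients of $M$ solve autonomous polynomial differential equations in $x$ and in $t$, and $M(\cdot\,;0,0)$ determines $p$. Since $\|M\|=\sqrt R$ on $\R$, the coefficients are bounded. So $p$ is bounded together with all its derivatives.

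On a smooth curve $w^2=R(z)$, let $f$ and $g$ be the odd Abelian integrals with real periods whose only singularities are at infinity, with $f=z+\bO(1)$ and $g=2z^2+\bO(1)$ on the sheet $w\sim-z^{n+1}$. Then $\Im f$ and $\Im g$ are single-valued harmonic functions, odd in $w$. By uniqueness they change sign under $(z,w)\mapsto(\bar z,\bar w)$, so they vanish over $\R$. We write $f_\pm,g_\pm$ for these integrals on $\Gamma_\pm$.

\subsection{The Jost functions}\label{sec:Jost}
Let $M_\pm$ be the matrices \eqref{M} of $p_\pm$. Fundamental solutions grow at most exponentially in $x$. By Assumption \ref{asum}, the limits
\[
T_\pm(z)=\lim_{x\to\pm\infty}\Phi(z;x,0)^{-1}\Phi_{p_\pm}(z;x,0)
\]
are therefore attained faster than exponentially, locally uniformly in $z\in\C$. The matrices
\[
L_\pm(z)=T_\pm(z)M_\pm(z;0,0)T_\pm(z)^{-1}
\]
are entire, trace-free and Hermitian on $\R$, and $L_\pm^2=R_\pm I$. They vanish nowhere, since the roots of $R_\pm$ are simple. Thus
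\[
\ell(P)=\ker(L_\pm(z)-w),\qquad P=(z,w)\in\Gamma_\pm,
\]
is a line that depends holomorphically on $P$. If $e(P)$ is a local holomorphic nonvanishing vector in $\ell(P)$, then $\|L_\pm\|\asymp1$ gives, locally,
\begin{equation}\label{conj}
\big|\det\big(e(z,w),e(z,-w)\big)\big|\asymp|w|.
\end{equation}

The following facts are standard; compare \cite{BLS1,FLYZ,GJZZ1}.

\begin{proposition}\label{pro:Jost}
Over $\Omega$, the lines on the principal sheets of $\Gamma_\pm$ are spanned by holomorphic vectors $e_\pm(z)$, of length one for real $z$, with the following properties.
\begin{itemize}
\item[\rm(a)] For each fixed $(x,t)$, we have $\Phi\cdot(e_-,e_+)e^{i(zx+2z^2t)\sigma_3}=I+\bO(z^{-1})$ in $\Omega$. In particular, $a:=\det(e_-,e_+)=1+\bO(z^{-1})$, and we may assume $|a|\ge1/2$ in $\Omega$.
\item[\rm(b)] The ratio $(\Phi e_-)_2/(\Phi e_-)_1$ has an asymptotic expansion $\sum_{k\ge1}r_kz^{-k}$ in $\Omega$, locally uniformly in $x$, where
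\begin{equation}\label{rec}
2ir_1=\bar q,\qquad 2ir_{k+1}=\partial_xr_k+q\sum_{j=1}^{k-1}r_jr_{k-j}.
\end{equation}
\item[\rm(c)] For real $z$ we have $e_-=ae_+^\sharp+be_+$, where $b(\lambda)$ decays faster than every power.
\end{itemize}
\end{proposition}
\begin{proof}
Near $z=\infty$, the matrix $M_\pm$ has a holomorphic eigenvector matrix $Y=I+\bO(z^{-1})$ that has determinant one and is unitary on $\R$. This estimate is uniform in $(x,t)$ and can be differentiated. By \eqref{M}, the Lax pair of $p_\pm$ has a solution $Ye^{-i\theta\sigma_3}$ with $\theta(z;0,0)=0$. Here $\theta$ is real on $\R$, and substitution gives $\theta_x=z+\bO(z^{-1})$ and $\theta_t=2z^2+\bO(z^{-1})$. Hence $\Im\theta_x\ge0$ in $\Omega$.

Consider the solutions of $\Psi_x=A\Psi$ that are asymptotic to the first column of this matrix at $-\infty$ (for $p_-$) and to the second column at $+\infty$ (for $p_+$). After the exponential is removed, they solve Volterra equations whose kernels are bounded by $C|q-p_\pm|$, uniformly in $\Omega$. Iteration and integration by parts give full expansions in $1/z$. These solutions also satisfy the $t$-equation, since $q-p_\pm$ decays together with its derivatives. At $t=0$ they are columns of $\Phi T_\pm Y(z;0,0)$, which defines $e_\pm$ and proves (a).

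The recursion \eqref{rec} comes from the Riccati equation $s_x=2izs-\bar q-qs^2$ for $s=\Psi_2/\Psi_1$. On $\R$, the ratio for $\Phi e_+^\sharp$ has the same expansion. So $b=\det(e_+^\sharp,e_-)$ decays faster than every power.
\end{proof}

\begin{proposition}\label{pro:distinct}
The four lines over $z$ are distinct, except for $z$ in a closed discrete subset of $\C$.
\end{proposition}
\begin{proof}
By \eqref{conj}, it suffices to show that $L_+$ and $L_-$ have no common eigenvector outside such a set. This means that the entire function $\det[L_+,L_-]$ is not identically zero.

Suppose that it is. For large real $z$, the Hermitian matrices $L_\pm$ then have the same eigenlines. Since $a\ne0$, we get $L_+e_\mp=\pm\sqrt{R_+}\,e_\mp$ with $\sqrt{R_+}\sim z^{n_++1}$, and this extends to $\Omega$. By Proposition \ref{pro:Jost}(a), the entire matrix $M=\Phi L_+\Phi^{-1}$, taken at $t=0$, equals $\sqrt{R_+}(\sigma_3+\bO(z^{-1}))$ in $\Omega$. By symmetry the same holds in the lower half-plane. So $M$ is a polynomial that satisfies the first two equations in \eqref{M}.

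Now $M$ and $M_+$ are bounded solutions of the same autonomous system in $x$, and their difference decays faster than exponentially at $+\infty$. Gronwall's inequality gives $M=M_+$. Hence $q_0=p_+(\cdot,0)$, contrary to Assumption \ref{asum}.
\end{proof}

\subsection{Estimates near infinity}
Let $\theta(z)=2tz^2+xz+c_0+c/(2z)+\bO(z^{-2})$ be holomorphic for $|z|\ge\varrho$ and real on $\R$. Put
\begin{equation}\label{Next}
(n_-,n_+)=\Phi(z;x,t)(e_-,e_+)e^{i\theta\sigma_3},\qquad s=\max_{z\in\Omega,\,|z|=\varrho}\log^+\|(n_-,n_+)\|.
\end{equation}

\begin{proposition}\label{pro:inf}
We have $\log|n_\pm|\le s\varpi$ in $\Omega$. If $(x,c,s)$ and $(x',c',s')$ come from two such choices with the same $t$, then
\begin{equation}\label{massest}
\Big|\int_x^{x'}|q(\cdot,t)|^2-(c'-c)\Big|\le C(1+s+s'),
\end{equation}
where $C$ depends only on $q_0$ and $\varrho$.
\end{proposition}
\begin{proof}
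The vectors $n_\pm$ are holomorphic and bounded in $\Omega$, and have length one on $\R$. The two-constants theorem gives the first claim. Since $|n_-||n_+|\ge|a|$, it follows that $\big|\log|n_-(iy)|\big|\le C(1+s)/y$.

Let $\Psi=\Phi e_-$. By Proposition \ref{pro:Jost}(b), $(\log\Psi_1)_x=-iz+|q|^2/(2iz)+\bO(z^{-2})$. Also $\Im\theta(iy)=xy-c/(2y)+\bO(y^{-2})$. Hence
\[
\lim_{y\to\infty}2y\big(\log|n_-'(iy)|-\log|n_-(iy)|\big)=c'-c-\int_x^{x'}|q|^2,
\]
where $n'_-$ belongs to the second choice. This proves \eqref{massest}.
\end{proof}

\section{The extremal problem and the proof of Theorem \ref{thm:curve}}\label{sec:ext}

\subsection{Local structure}\label{sec:local}
Consider an S-configuration. For each local branch of $\sqrt Q$ there is exactly one function $h$ with $\dif h=\Im(\sqrt Q\dif z)$ and $|h|=U$. After reflection in $\R$, these functions define a single-valued harmonic function $h$ on $\Gamma_\xi$, odd in $w$. Therefore $\sqrt Q\dif z$ has real periods, and
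\begin{equation}\label{Ufg}
U=|\Im(\xi f+g)|,
\end{equation}
where $f,g$ belong to $\Gamma_\xi$. Since $h$ vanishes over $\R$, we have $Q\ge0$ on $\R$. Since $h$ is odd, the roots of $R_\xi$ in $\C^+$ lie on $K$.

If $c\in K$ and $Q$ has order $k-2$ at $c$, then $U=|\Re\zeta^{k/2}|$ in a suitable local coordinate $\zeta$, and $k$ arcs of $K$ meet at $c$. Near infinity,
\begin{equation}\label{Theta}
U=|\Im\Theta|,\qquad \Theta(z)=2z^2+\xi z+\frac{\fm(\xi)}{2z}+\bO(z^{-2}).
\end{equation}
For large $\varrho$, the set $D\cap\Omega$ consists of the two regions $\{\pm\Im\Theta>0\}$, and on them $\kappa$ lies on the principal sheet of $\Gamma_\pm$.

\subsection{Existence and uniqueness}
We first construct a minimizer. Consider functions $u\ge0$ on the part of $\Gamma$ over $\C^+$ that are of class $H^1$ over bounded sets, vanish over $\R$, and have \emph{at most one nonzero value over almost every $z$}. Over $\Omega$, let $u_1,u_2$ be the values on the principal sheets of $\Gamma_+,\Gamma_-$, and let $u_3,u_4$ be the other two. With $v=u_1-u_2$ and $h_0=\Im(2z^2+\xi z)$, set
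\[
J(u)=\int_{\C^+\setminus\Omega}\sum_{j=1}^4|\nabla u_j|^2+\int_\Omega\big(|\nabla(v-h_0)|^2+|\nabla u_3|^2+|\nabla u_4|^2\big)-2\int_{\C^+\cap\{|z|=\varrho\}}v\,\partial_rh_0\,|\dif z|.
\]
The first sum runs over all four sheets. By Green's formula, if two such functions agree outside a bounded set, their values of $J$ differ by the difference of their Dirichlet integrals.

The functional is finite when $u_1,u_2$ are the positive and negative parts of $h_0$, cut off near $|z|=\varrho$, and $u_3=u_4=0$. By the trace inequality, the last term of $J$ is bounded by a constant times the square root of the first. The constraint survives weak limits by Rellich's theorem. So $J$ has a minimizer $u$.

Let $U=\sum_ju_j$ and $Q=-4(\partial U)^2=-4\sum_j(\partial u_j)^2$, and extend $Q$ by $Q(\bar z)=\overline{Q(z)}$. Let $X$ be a smooth vector field with compact support, tangent to $\R$ and vanishing near $\cB$. Its flow lifts to $\Gamma$, and composition with the flow preserves the constraint. Minimality gives
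\[
\Re\int_{\C^+}Q\,\bar\partial X=0.
\]
Hence $Q$ is holomorphic off $\cB\cup\overline\cB$. It is locally integrable, so its poles are at most simple. In $\Omega$ we have $|Q-(4z+\xi)^2|\le C(|z|F+F^2)$ with some $F\in L^2$. The mean value inequality on discs of radius $|z|/2$ shows that $Q-(4z+\xi)^2\to0$ at infinity. Thus $Q$ is as in Definition \ref{def:S}(a).

Since $|\nabla u_j|\le|\nabla U|=|Q|^{1/2}$, the function $U$ is continuous, and so is $u$ away from $\cB$. Let $\kappa(z)$ be the point over $z\in D\setminus\cB$ at which $u>0$. A continuous section over a punctured disc lies on an unramified sheet, so $\kappa$ extends to $D$. Near $\kappa(z)$ the function $u$ can be varied freely, so $U$ is harmonic in $D$.

Near a point of $\C^+$ where $Q\ne0,\infty$, take a primitive $\Theta$ of $\sqrt Q$ as coordinate. The identity $4(\partial U)^2=-Q$ says that $U$ is a function of $\Im\Theta$ alone, with slope $\pm1$ almost everywhere. This function is linear wherever it is positive, so it has at most one zero. Hence $U=|\Im\Theta+\mathrm{const}|$. The same argument applies in a half-disc around a real point with $Q>0$. A real point with $Q<0$ cannot occur, since $U$ would vanish identically near it. This proves property (a).

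If $\kappa$ were on the same sheet on both sides of an arc of $K$, harmonic replacement of $u$ in a small disc on that sheet would lower $J$. This proves (b). On each of the two regions of $D\cap\Omega$, the function $v$ equals $U$, $-U$ or $0$. Since $\nabla(v-h_0)\in L^2(\Omega)$, property (c) follows.

For uniqueness, encode two S-configurations by functions $u$ and $u'$, where $u=U$ on the image of $\kappa$ and $u=0$ elsewhere. The function $\delta=\sum_j|u_j-u'_j|$ is continuous, vanishes on $\R$, and is bounded by \eqref{Theta}. Outside a finite set, we can number the sheets locally so that $u_3=u_4=0$ and $h=u_1-u_2$ is harmonic. A check of cases gives
\[
\delta=\max\{U'-2u_1'+h,\ U'-2u_2'-h\}.
\]
Each $U'-2u_j'$ is locally a harmonic function or the modulus of one. So $\delta$ is subharmonic off a finite set, and therefore $\delta=0$.

Finally, $Q$ has a real zero. Otherwise $D$ would contain a one-sided neighborhood of $\R$, along which $\kappa$ would pass from $\Gamma_-$ to $\Gamma_+$. Since $Q$ has at most $2m$ poles and $2m+2$ zeros, and its real zeros have even order, we get $\deg R_\xi\le4m$. This proves Theorem \ref{thm:curve}(a).

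\subsection{The wedge}
Let $\theta=\xi f_++g_+$ and $U=|\Im\theta|$, and let $\kappa(z)$ be the point of $\Gamma_+$ over $z$ at which $\Im\theta>0$. Properties (a) and (b) of Definition \ref{def:S} hold. For fixed large $\varrho$ and large $\xi$, we have $\Im\theta>0$ on the principal sheet over the open semicircle $|z|=\varrho$. So the part of $\Omega$ where $\Im\theta<0$ on that sheet is a union of components of $D$. Moving $\kappa$ there to the principal sheet of $\Gamma_-$ gives an S-configuration. Hence $R_\xi=R_+$, and $\kappa\in\Gamma_+$ over $|z|<\varrho$. Large negative $\xi$ are treated in the same way.

Now let $R_+=R_-\ne1$. If the two ends in Theorem \ref{thm:curve}(b) lie in different components of $\{\Im\theta\ne0\}$, we transfer $\kappa$ from $\Gamma_+$ to its copy $\Gamma_-$ over the component of $\arg z=3\pi/4$. This gives an S-configuration with $R_\xi=R_+$. Conversely, if $R_\xi=R_+$, then $U=|\Im\theta|$ by \eqref{Ufg}, and the two ends are separated because $\kappa$ is continuous. This proves the description of $W$. It also shows that $W$ is open, since a connecting path persists under small changes of $\xi$.

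Suppose that $W$ is empty. Give a pair $(P,\xi)$, with $P\in\Gamma_+$ over $z\in\C^+$ and $\Im\theta(P)>0$, the label $\pm$ if $\kappa(z)\in\Gamma_\pm$. Every component of $D$ is unbounded, by the maximum principle. So the label records the end to which $z$ can be joined in $D$, and it is locally constant in $(P,\xi)$. Letting $\xi\to\pm\infty$, we see that the label is the sign of $\Im f_+(P)$ whenever this is nonzero. Since $\Im f_+$ takes both signs near each of its zeros, $\Im g_+$ cannot be positive at such a zero. By oddness, $\Im g_+=0$ wherever $\Im f_+=0$. Thus both vanish over an analytic arc in $\C^+$, near a branch point.

Let $\tau$ be the holomorphic function equal to $\bar z$ on this arc. The real rational function $v=g_+'/f_+'=4z+\bO(1)$ satisfies $v\circ\tau=v$, so $\tau$ is algebraic. Moreover $\tau$ preserves the differential $f_+'(z)^2\dif z^2$, whose only multiple pole is at infinity. So any continuation of $\tau$ to infinity tends to infinity. Since $v$ is injective there, $\tau(z)=z$. The arc is then real, which is a contradiction. This proves Theorem \ref{thm:curve}(b).

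\subsection{Regular rays}
If $Q$ has no poles, then $Q=(4z+\xi)^2$, and $\xi$ is regular unless a point of $\cB$ has real part $-\xi/4$. Otherwise let $Q$ have $m'\ge1$ pairs of poles, $j$ pairs of zeros of odd order, $l$ pairs of non-real zeros of even order, and $r$ real zeros. The genus of $\Gamma_\xi$ is $\gamma=m'+j-1$. Counting zeros gives
\begin{equation}\label{count}
j+2l+r\le m'+1,
\end{equation}
with equality only if the odd zeros are simple and the even zeros are double.

The real rational functions with leading term $16z^2$ and these multiplicities form a manifold, with the positions of the zeros and poles as coordinates. Near $Q$ we impose the analytic equations saying that $\sqrt Q\dif z$ has real periods and no residue at infinity. If $Q$ has a double zero $c\in K$, we also require the integral between the two points over $c$ to be real. Let $V$ be the common kernel of the differentials of these equations. Locally, their solutions lie in a submanifold of dimension $\dim V$.

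A vector in $V$ gives an odd differential $\omega=\delta\sqrt Q\dif z$ on $\Gamma_\xi$ without residues. Its periods define a class in $H^1(\R)$ of the compact curve, invariant under $(z,w)\mapsto(\bar z,\bar w)$. This involution reverses the intersection form, so the invariant classes form a space of dimension $\gamma$.

If the periods vanish, then $\omega=\dif F$, where $F$ is meromorphic, odd and real over $\R$. The values of $F$ at the even zeros of $Q$ account for at most $r+2l$ real parameters, and for one fewer if the additional equation is present. If these values vanish too, then $F/\sqrt Q$ is bounded near every zero and pole of $Q$ and near infinity. It is then a real constant, and the vector is a translation. Therefore
\[
\dim V\le\gamma+r+2l+1=m'+j+2l+r\le2m'+1.
\]
By \eqref{count}, the bound improves to $2m'$ if $Q$ has a multiple zero on $K$ or a real zero that is not double.

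The function $Q$ determines $\xi$ and $m'$ points of $\cB$. Each remaining point of $\cB$ adds two real parameters, but at most one if it lies on $K$. So the irregular pairs $(\cB,\xi)$ are covered by countably many smooth images of manifolds of dimension at most $2m$. They form a null set in $(\C^+)^m\times\R$, and Fubini's theorem applies.

If $m=1$, the substitutions $z\mapsto\alpha z+\beta$ with $\alpha>0$ and $\beta\in\R$ act transitively on $\cB$, preserve regularity, and change $\xi$ affinely. So no position is exceptional. This completes the proof of Theorem \ref{thm:curve}. \qed

\section{Asymptotic analysis on an arbitrary ray}\label{sec:arb}
Fix $\xi$ and its S-configuration. From now on $\Phi(z)=\Phi(z;\xi t+x,t)$, where $t\ge0$ and $x$ stays in a fixed bounded interval.

\subsection{Local frames}
For $z\in D$, let $e(z)$ be a unit vector in $\ell(\kappa(z))$, and define
\begin{equation}\label{cN}
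\cN(z)=\max\big\{|\Phi(z)e(z)|\,e^{tU(z)},\ \|\Phi(z)\|\,e^{-tU(z)}\big\}.
\end{equation}
On $K\cup\R$ put $\cN=\|\Phi\|$. Since $\det\Phi=1$, we have $|\Phi e|\,\|\Phi\|\ge1$. Hence
\begin{equation}\label{basic}
\big|\log\|\Phi\|-tU\big|\le\log\cN,\qquad \cN=1\ \text{ on }\R.
\end{equation}

A \emph{frame} on a relatively open set in $\overline{\C^+}$ consists of a holomorphic function $\varphi$ with $|\Re\varphi|=U$ and two pointwise independent holomorphic vectors $e_1,e_2$. We require that $e_1\in\ell(\kappa)$ where $\Re\varphi>0$, and that $e_2\in\ell(\kappa)$ where $\Re\varphi<0$. The frame defines the holomorphic matrix
\begin{equation}\label{N}
N(z)=\Phi(z)(e_1,e_2)e^{t\varphi\sigma_3},\qquad \det N=\det(e_1,e_2).
\end{equation}
Since $\|\Phi\|\asymp|\Phi e_1|+|\Phi e_2|$, we have
\begin{equation}\label{compare}
\|N\|\asymp\cN
\end{equation}
on compact subsets of the domain of the frame, with constants independent of $t$.

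Frames are available in the following situations.
\begin{itemize}
\item Near a point of $D$, take for $e_2$ a constant vector transversal to $e_1$.
\item Near a point of $K\setminus\cB$ that is neither a zero of $Q$ nor a resonance, take $e_1,e_2$ from the two adjacent sheets. This is where Definition \ref{def:S}(b) is used.
\item Near a real point with $Q\ne0$, take $e_2=e_1^\sharp$. We call this frame \emph{symmetric}.
\item In $\Omega$, take $(\varphi,e_1,e_2)=(i\Theta,e_-,e_+)$ with $\Theta$ from \eqref{Theta}. We call this frame \emph{exterior}.
\end{itemize}
The points not covered by this list form a set $\cC\subset(K\cup\R)\cap\{|z|<\varrho\}$. It is finite by Proposition \ref{pro:distinct}.

\subsection{The maximum principle}
\begin{proposition}\label{pro:max}
Let $\cN_k$ correspond to a sequence $(x_k,t_k)$, and let $s_k\to\infty$. Suppose that $\log\cN_k\le(1+o(1))s_k$ locally uniformly in $\overline{\C^+}\setminus\cC$. Then $\log\cN_k=o(s_k)$ locally uniformly in this set.
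\end{proposition}
\begin{proof}
Set
\[
v(z)=\limsup_{k\to\infty,\ z'\to z}s_k^{-1}\log\cN_k(z').
\]
Then $0\le v\le1$. By \eqref{compare}, we may locally replace $\log\cN_k$ by the subharmonic function $\log\|N_k\|$. Thus $v$ is locally a decreasing limit of regularized suprema of subharmonic functions, and so it is subharmonic in $\C^+\setminus\cC$.

In a small half-disc around a point of $\R\setminus\cC$, the function $\log\|N_k\|$ is bounded on the diameter, uniformly in $k$. The two-constants theorem gives $v\le Cy$ near that point. So the bounded subharmonic function $v$ has zero boundary values except at finitely many points. Hence $v=0$.
\end{proof}

\begin{proposition}\label{pro:ot}
For $x=0$ we have $\sup_{\overline{\C^+}}\log\cN=o(t)$.
\end{proposition}
\begin{proof}
Let $s(t)$ be the supremum of $\log\cN$ over the half-disc $|z|\le\varrho$. Proposition \ref{pro:inf} with $\theta=t\Theta$ gives $\log\cN\le s(t)+C$ in all of $\overline{\C^+}$.

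Suppose that $s_k=s(t_k)\ge\delta t_k$ for some $\delta>0$ and $t_k\to\infty$. By Proposition \ref{pro:max}, $\log\cN_k=o(s_k)$ locally uniformly away from $\cC$. Since $U$ vanishes on $\cC$, we can choose a small disc around each $c\in\cC$ on which $U\le\delta/8$. On its boundary, $\log\|\Phi\|\le o(s_k)+\delta t_k/8$. If $c$ is real, we use here that $\|\Phi(\bar z)\|=\|\Phi(z)\|$. As $\Phi$ is entire, the same bound holds inside the disc. So $\log\cN_k\le o(s_k)+\delta t_k/4$ there. Altogether $s_k\le o(s_k)+s_k/4$, which is a contradiction.
\end{proof}

\section{Asymptotic analysis on a regular ray}\label{sec:reg}
In this section $\xi$ is regular. Fix small disjoint discs around the points of $\cC$. Let $S=S(x,t)\ge1$ be the supremum of $\cN$ over the closed half-disc $|z|\le\varrho$ with these open discs removed.

\subsection{Local estimates}
\begin{proposition}\label{pro:loc}
A punctured neighborhood of each $c\in\cC$ is covered by finitely many frames for which
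\begin{equation}\label{loc}
\|N\|\le\big(C|z-c|^{-\alpha}+o(1)\big)S,\qquad |\det N|\ge C^{-1}|z-c|^{\beta},
\end{equation}
locally uniformly as $t\to\infty$, with constants $\alpha,\beta\ge0$. If $c$ is neither real nor a resonance, then $2\alpha+\beta\le1/2$.
\end{proposition}
\begin{proof}
By regularity there are three cases.

\emph{Case 1: $c$ is a real double zero of $Q$, or a resonance with $Q(c)\ne0$.} One arc of $K$ divides the half-disc, or the disc, into two parts. The two adjacent sheets are unramified. They define a matrix \eqref{N} that is holomorphic up to $c$, and $\det(e_1,e_2)$ has at most an isolated zero at $c$. We have $\|N\|\le CS$ on the circle and $\|N\|\le C$ on $\R$. The maximum principle gives \eqref{loc} with $\alpha=0$.

\emph{Case 2: $c$ is a pole of $Q$.} A single arc of $K$ ends at $c$. By Definition \ref{def:S}(b), the sheet of $\kappa$ is ramified at $c$. Choose a local coordinate $\zeta$ on $\Gamma$, odd in $w$, such that $U=|\Re\zeta|$ and $\kappa$ corresponds to $\Re\zeta>0$. Let $e(\zeta)$ be a nonvanishing holomorphic vector in $\ell$. Then $(\zeta,e(\zeta),e(-\zeta))$ is a frame for $\zeta\ne0$, and $N$ is holomorphic in a full $\zeta$-disc. The maximum principle gives $\alpha=0$, and \eqref{conj} gives $\beta=1/2$.

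\emph{Case 3: $c\notin\cB$ is a simple zero of $Q$.} Let $\omega=e^{2\pi i/3}$, and choose a local coordinate with $U=\frac23|\Re\zeta^{3/2}|$. On the sectors $\Sigma_j=\{|\arg(\omega^j\zeta)|<\pi/3\}$, $j\in\mathbb Z/3$, the section $\kappa$ uses three different sheets. Let $v_j$ be nonvanishing holomorphic vectors in the corresponding lines. Put
\[
\tilde v_j=\det(v_{j+1},v_{j+2})\,v_j,\qquad
a_j=\begin{pmatrix}t^{1/6}y_j(t^{2/3}\zeta)\\ t^{-1/6}y_j'(t^{2/3}\zeta)\end{pmatrix},\qquad y_j(s)=\omega^j\operatorname{Ai}(\omega^js).
\]
We have $\sum_j\tilde v_j=0$ and $\sum_ja_j=0$, and $\det(a_0,a_1)$ is a nonzero constant. So there is a matrix $H$, holomorphic in the disc, with $Ha_j=\Phi\tilde v_j$ for all $j$.

On the double sector formed by $\Sigma_j$ and $\Sigma_{j+1}$, use the frame $(\varphi,\tilde v_j,\tilde v_{j+1})$ with $\varphi=\frac23(\omega^j\zeta)^{3/2}$. Then
\[
N=H\,(a_j,a_{j+1})e^{t\varphi\sigma_3}.
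\]
By the asymptotics of $\operatorname{Ai}(s)$ and $\operatorname{Ai}'(s)$ for $|\arg s|<\pi$, the factor after $H$ converges locally uniformly to an invertible matrix of norm $\bO(|\zeta|^{-1/4})$. Hence $\|H\|\le CS$ on the circle, and so also inside it. This gives $\alpha=1/4$. The determinant $\det(\tilde v_j,\tilde v_{j+1})$ has at most an isolated zero at $c$, and has none unless $c$ is a resonance.
\end{proof}

\subsection{Uniform bounds}
\begin{proposition}\label{pro:bdd}
The quantity $S$ is bounded. So are $q$ and each of its derivatives at the points $(\xi t+x,t)$. Moreover, for $x=0$, the exterior frame satisfies $N(iy)=I+\bO(y^{-1})$ uniformly in $t$.
\end{proposition}
\begin{proof}
Suppose that $S(x_k,t_k)\to\infty$, so that $t_k\to\infty$. Use Proposition \ref{pro:loc} near $\cC$, and Proposition \ref{pro:inf} with $\theta=t\Theta+xz$ in $\Omega$. They give $\cN_k=\bO(S)$ on each compact subset of $\overline{\C^+}\setminus\cC$. Proposition \ref{pro:max} with $s_k=\log S$ then yields $\log S=o(\log S)$, which is absurd.

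It follows that the vectors $n_\pm$ of \eqref{Next}, for this $\theta$, are bounded in $\Omega$ uniformly in $(x,t)$. Let $\nu=n_-/a$ in $\Omega$, and $\nu=n_+^\sharp$ in the reflected domain. By Proposition \ref{pro:Jost}(c), the jump of $\nu$ across $\R$ is $(b/a)e^{2i\theta}n_+$. Cauchy's formula gives
\[
\nu(z)=\binom10+\frac1{2\pi i}\int_{|\lambda|>\varrho}\frac{(b/a)e^{2i\theta}n_+}{\lambda-z}\dif\lambda-\frac1{2\pi i}\oint_{|\zeta|=\varrho}\frac{\nu(\zeta)}{\zeta-z}\dif\zeta .
\]
Since $b$ decays rapidly, $\nu$ has an asymptotic expansion along the imaginary axis whose coefficients and remainders are bounded uniformly in $(x,t)$. This proves the last claim. It also bounds the coefficients $r_k$ of $\nu_2/\nu_1$. By \eqref{rec}, $r_k$ is a nonzero multiple of $\partial_x^{k-1}\bar q$ plus a polynomial in lower derivatives. So all $x$-derivatives of $q$ are bounded, and \eqref{NLS} bounds the others.
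\end{proof}

\subsection{The limiting Lax matrix}
Fix a countable family of frames that covers $\overline{\C^+}\setminus\cC$. We include the exterior frame, the frames of Proposition \ref{pro:loc}, and symmetric frames along $\R\setminus\cC$. In a symmetric frame $N=(n,n^\sharp)$, so $N$ is bounded in a full disc. In the other frames we only use the points of $\C^+$.

Let $t_k\to\infty$ and $x=0$. By Proposition \ref{pro:bdd} and Montel's theorem, we may pass to a subsequence along which
\begin{equation}\label{sub}
q(\xi t_k+\cdot\,,t_k+\cdot)\to p\ \text{ in }C^\infty_{\rm loc}(\R^2),\qquad N\to N^\infty\ \text{ in each frame}.
\end{equation}

Consider two frames $\mu$ and $\nu$ on a component of their overlap in $D$. After replacing $(\varphi,e_1,e_2)$ by $(-\varphi,e_2,e_1)$ where necessary, both have $\Re\varphi=U$. Then $\varphi_\nu-\varphi_\mu=i\tau$ is an imaginary constant, and the first vectors of the two frames are proportional. Hence
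\begin{equation}\label{trans}
N_\nu=N_\mu\begin{pmatrix}d_1(z)e^{it\tau}&\bO(e^{-2tU})\\0&d_2(z)e^{-it\tau}\end{pmatrix},
\end{equation}
where $d_1$ and $d_2$ do not depend on $t$.

\begin{proposition}\label{pro:limit}
We have $p\in\cT(\Pi^2R_\xi)$, where $\Pi$ is as in Theorem \ref{mainthm}{\rm(c)} and does not depend on the sequence.
\end{proposition}
\begin{proof}
The limiting transition matrices in \eqref{trans} are diagonal. So
\[
G=-i\varphi'\,N^\infty\sigma_3(N^\infty)^{-1}
\]
does not depend on the frame. It is holomorphic in $\C^+\setminus\cC$ and trace-free, and $G^2=QI$. In a symmetric frame, the columns of $N^\infty$ are orthogonal on $\R$ and $-i\varphi'$ is real there. Thus $G$ is Hermitian on $\R\setminus\cC$, and it extends to the lower half-plane by reflection.

Write $Q=\rho^2R_\xi$, where $\rho$ is a real rational function with leading coefficient $4$, and put $M=G/\rho$. Locally,
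\begin{equation}\label{Mlim}
M=\pm\sqrt{R_\xi}\,N^\infty\sigma_3(N^\infty)^{-1}.
\end{equation}
So $M$ is holomorphic off $\cC\cup\overline\cC$. By \eqref{loc}, $M=\bO(|z-c|^{-2\alpha-\beta})$ near $c\in\cC$, and the singularities are at most poles. There is no pole at a real point, because $\|M\|=\sqrt{R_\xi}$ on $\R$. There is none at a non-real point that is not a resonance, because $2\alpha+\beta<1$ there. The exterior frame shows that $M$ is rational, with $M=\sqrt{R_\xi}(\sigma_3+o(1))$ at infinity.

Hence $\Pi M$ is a polynomial, for a $\Pi$ that depends only on the exponents in \eqref{loc}. Now apply the same construction at the points $(\xi t_k+x',t_k+t')$. It gives $\Phi_p(z;x',t')\,\Pi M(z)\,\Phi_p(z;x',t')^{-1}$, which is therefore a polynomial of the same form. This matrix satisfies \eqref{M} with $R=\Pi^2R_\xi$.
\end{proof}

\begin{remark}\label{rem:res}
For a fixed regular $\xi$, resonances are unstable under perturbations of $q_0$. By \eqref{conj}, a resonance $c$ is a zero of the Wronskian of a solution from $\Gamma_+$ and a solution from $\Gamma_-$. At $c$, both are multiples of one solution $\psi$. A compactly supported variation $\delta q$ changes the Wronskian, to first order, by a nonzero multiple of $\int(\delta q\,\psi_2^2+\overline{\delta q}\,\psi_1^2)\dif x$. This real-linear map is onto $\C$ unless $\psi_2=\epsilon\bar\psi_1$ with a constant $|\epsilon|=1$. By \eqref{lax}, the latter forces $|q_0|\equiv\Im c$, which a preliminary perturbation rules out. Since $K$ is one-dimensional, almost every small perturbation in a suitable finite-dimensional family has no resonance.
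\end{remark}

\section{Proof of Theorem \ref{mainthm}}\label{sec:proof}

\paragraph{\bf Proof of (a)}
Formula \eqref{growth} follows from \eqref{basic} and Proposition \ref{pro:ot}. For \eqref{mass}, apply \eqref{massest} to the phases $\theta=t\Theta$ of the two rays. By \eqref{Theta}, $c=t\fm(\xi_1)$ and $c'=t\fm(\xi_2)$. We have $s+s'=o(t)$ by Proposition \ref{pro:ot}. If both rays are regular, then $s+s'=\bO(1)$ by Proposition \ref{pro:bdd}.

\vspace{2mm}
\paragraph{\bf Proof of (c)}
This is the content of Propositions \ref{pro:bdd} and \ref{pro:limit}.

\vspace{2mm}
\paragraph{\bf Proof of (b)}
Now $\Pi=1$. Let $\chi(t)=(e^{it\tau})_\tau$, where $\tau$ runs over the countably many constants in \eqref{trans}. The closure $\mathbb G$ of $\chi(\R)$ is a compact metrizable group. Each of its elements is a limit of $\chi(t_k)$ for some $t_k\to+\infty$.

We claim that if $\chi(t_k)\to\chi$, then the limit $p$ in \eqref{sub} depends only on $\chi$. Let $N^\infty$ and $\tilde N^\infty$ come from two sequences with the same $\chi$. By \eqref{trans} they have the same transition matrices, so
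\[
E=\tilde N^\infty(N^\infty)^{-1}
\]
does not depend on the frame. It has determinant one. The symmetric frames show that it is unitary on $\R$, so it extends by reflection. As in the proof of Proposition \ref{pro:limit}, \eqref{loc} shows that its singularities are removable. It is bounded at infinity, and $E(iy)\to I$ by Proposition \ref{pro:bdd}. Liouville's theorem gives $E=I$. The two matrices \eqref{Mlim} therefore coincide, and so do the two solutions, by Section \ref{sec:AG}.

Denote this solution by $p^\chi\in\cT(R_\xi)$. A diagonal argument shows that $\chi\mapsto p^\chi$ is continuous from $\mathbb G$ to $C^\infty_{\rm loc}(\R^2)$. By compactness,
\[
q(\xi t+\cdot\,,t+\cdot)-p^{\chi(t)}\to0\qquad\text{in }C^\infty_{\rm loc}(\R^2).
\]
Let $p_\xi$ be the solution $p^\chi$ for the identity element of $\mathbb G$. Replacing $t_k$ by $t_k+t$ shows that $p^{\chi(t)}=p_\xi(\xi t+\cdot\,,t+\cdot)$. This is \eqref{pointwise}, and Theorem \ref{mainthm} is proved. \qed

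\appendix
\section{Global existence}\label{app}
Let $\eta(x)$ be a smooth real function equal to $0$ for $x\le-1$ and to $1$ for $x\ge1$, and put $p=\eta p_++(1-\eta)p_-$. The function $u=q-p$ solves
\[
iu_t+u_{xx}+2\big(|u+p|^2(u+p)-|p|^2p\big)+r=0,
\]
where $r=ip_t+p_{xx}+2|p|^2p$ is smooth and supported in $|x|\le1$. The usual contraction argument gives a unique local solution in $H^1$. The usual Sobolev and weighted energy estimates keep it in the Schwartz class as long as its $H^1$ norm stays bounded. So it suffices to bound this norm on a finite interval of existence $|t|<T$. The constants below may depend on $T$.

We first bound the local mass. Let $x\ge0$. Holomorphic line bundles on open Riemann surfaces are trivial, so there is a nowhere vanishing holomorphic vector $e(P)\in\ell(P)$ on $\Gamma_+$. The function
\[
F(P)=|\Phi(z;x,t)e(P)|\,e^{x\Im f_+(P)}
\]
is subharmonic. Let $S$ be its maximum over $|z|\le2\varrho$. By the maximum principle and the symmetry $\sharp$, it is comparable to the maximum over the upper semicircle $|z|=2\varrho$.

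Take $\theta=xf_++2tz^2$ in \eqref{Next}, with $f_+$ on the principal sheet, where $\Im f_+\ge0$ in $\Omega$. For $z\in\Omega$ with $|z|\le2\varrho$, both $\|(n_-,n_+)\|$ and the larger value of $F$ over $z$ are comparable to
\[
\max\big\{|\Phi e_+|e^{x\Im f_+},\ \|\Phi\|e^{-x\Im f_+}\big\}\ge C^{-1}.
\]
Proposition \ref{pro:inf} gives $S\le CS^\vartheta$, where $\vartheta=\max_{|z|=2\varrho}\varpi<1$. So $S\le C$ uniformly in $x\ge0$. By \eqref{massest}, $\int_x^{x+1}|q|^2\le C$. The same argument on $\Gamma_-$ treats $x\le0$.

Summing the Sobolev inequality over unit intervals now gives
\[
\|u\|_{L^4}^4\le C\|u\|_{L^2}\|u\|_{H^1}.
\]
Consider the Hamiltonian
\[
\mathcal H=\int_\R\Big(|u_x|^2-|u+p|^4+|p|^4+4|p|^2\Re(\bar pu)-2\Re(\bar ru)\Big)\dif x .
\]
For a large constant $C_1$, the quantity $\mathcal E=\mathcal H+C_1(1+\|u\|_{L^2}^2)$ is comparable to $1+\|u\|^2_{H^1}$. Only the explicit time dependence of $p$ and $r$ contributes to $\dif\mathcal H/\dif t$. Hence
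\[
\Big|\frac{\dif\mathcal E}{\dif t}\Big|\le C\Big(1+\int_\R(|u|^2+|u|^3)\dif x\Big)\le C\mathcal E,
\]
and Gronwall's inequality gives the required bound.

\end{document}
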